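\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\nat}{\natural}
\newcommand{\p}{\partial}
\newcommand{\hp}{\hat{\partial}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\hCF}{\widehat{\operatorname{CF}}}
\newcommand{\St}{\operatorname{St}}

\begin{document}

\title[Periodic orbits in dimension four]{Periodic Orbits of Hamiltonian
Diffeomorphisms of Closed Symplectic Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


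\begin{abstract}
We study Hamiltonian diffeomorphisms of an arbitrary closed symplectic
four-manifold whose periodic points are all non-degenerate. We prove that if
such a map has finitely many periodic points, then the manifold is a rational
surface and the number of these points is the sum of its Betti numbers. Thus,
for strongly non-degenerate maps, the Hofer--Zehnder conjecture holds on every
closed symplectic four-manifold, and the Conley conjecture holds on every one
that is not a rational surface.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
This paper concerns Hamiltonian diffeomorphisms with finitely many periodic
points on closed symplectic four-manifolds. Assuming that these points are
non-degenerate, we determine how many of them there are and which smooth
manifolds can occur. No condition is imposed on the symplectic form, the first
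Chern class, the fundamental group or the quantum homology.

The question lies between two conjectures. The \emph{Conley conjecture}
predicts that on most closed symplectic manifolds every Hamiltonian
diffeomorphism has infinitely many periodic points. On symplectically
aspherical manifolds it was proved in \cite{SZ} for non-degenerate maps and in
\cite{FH,Hi,Gi} in general; see \cite{GG15} for a survey. These results and
their later extensions are contained in a theorem of Ginzburg and G\"urel
\cite{GG19}: the conjecture holds unless some $A\in\pi_2(M)$ has $\omega(A)>0$
and $c_1(A)>0$. In dimension four this leaves out a great deal. Such a class
exists on every blow-up and on every ruled surface, and also on every simply
connected manifold for which $c_1$ is not a multiple of $[\omega]$.

The \emph{Hofer--Zehnder conjecture} \cite[p.~263]{HZ} is meant to apply to
all closed symplectic manifolds. In its non-degenerate form it says that a
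Hamiltonian diffeomorphism with more fixed points than the sum of the Betti
numbers has infinitely many periodic points. For $S^2$ this is a theorem of
Franks \cite{Fr}. G\"urel \cite{Gu} proved a counterpart for systems on $\R^4$
that are linear and hyperbolic at infinity, with real eigenvalues, when all
periodic points are non-degenerate; see \cite{GG14} for related results on
closed manifolds. Shelukhin \cite{Sh22} then established the conjecture for
monotone manifolds with semisimple even quantum homology, allowing degenerate
points counted homologically. His theorem was extended to semipositive
manifolds by Atallah and Lou \cite{AL} and to toric manifolds by Bai and Xu
\cite{BX}; see also \cite{CGG22a}. All of these proofs need the quantum
homology, or a deformation of it, to be semisimple, and in dimension four this
confines them to rational surfaces.

A complementary result is due to Bai, Shelukhin, Wilkins and Xu \cite{BSWX},
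following \cite{CGG22b,Sh20}. They show that a manifold carrying a
\emph{pseudo-rotation}, i.e., a Hamiltonian diffeomorphism with the
homologically minimal number of periodic points, is covered by holomorphic
spheres. This does not address maps whose number of periodic points is finite
but larger than the minimum. Ruling such maps out is the main work of the
present paper.

\subsection{Main results}
A Hamiltonian diffeomorphism is \emph{strongly non-degenerate} if the fixed
points of all its iterates are non-degenerate. By a \emph{rational surface} we
mean a four-manifold diffeomorphic to $S^2\times S^2$ or to $\CP^2$ blown up at
$k\geq0$ points.

\begin{Theorem}
\label{thm:main}
Let $\varphi$ be a strongly non-degenerate Hamiltonian diffeomorphism of a
closed connected symplectic four-manifold $(M,\omega)$. Assume that $\varphi$
has finitely many periodic points. Then $M$ is a rational surface, every
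periodic point of $\varphi$ is fixed, and the number of these points is
$\dim H_*(M;\Q)$.
\end{Theorem}

Each iterate of a strongly non-degenerate map has finitely many fixed points.
Hence such a map has infinitely many periodic points exactly when it has simple
periodic orbits of arbitrarily large period, and the theorem yields the two
conjectures in the following form.

\begin{Corollary}[Hofer--Zehnder conjecture]
\label{cor:HZ}
Let $\varphi$ be a strongly non-degenerate Hamiltonian diffeomorphism of a
closed connected symplectic four-manifold $M$. If $\varphi$ has more than
$\dim H_*(M;\Q)$ periodic points, then it has simple periodic orbits of
arbitrarily large period. The same is true if $\varphi$ has a saddle-center,
i.e., a periodic point with exactly two eigenvalues on the unit circle.
\end{Corollary}

\begin{Corollary}[Conley conjecture]
\label{cor:Conley}
Let $M$ be a closed connected symplectic four-manifold which is not a rational
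surface, or else the cubic surface with its monotone form. Then every strongly
non-degenerate Hamiltonian diffeomorphism of $M$ has simple periodic orbits of
arbitrarily large period.
\end{Corollary}

Corollary \ref{cor:Conley} applies, for example, to every symplectic form on a
surface of general type, on an irrational ruled surface, and on any blow-up ofthese manifolds, of $T^4$ or of a K3 surface.

\begin{Remark}
The list of smooth manifolds in Theorem \ref{thm:main} is sharp. Every rational
surface carries a toric symplectic form, and a generic element of the torus
satisfies the hypotheses of the theorem. The cubic surface shows that the
symplectic form matters too. We do not know whether only toric forms can occur.
\end{Remark}

\begin{Remark}
Strong non-degeneracy is a $C^\infty$-generic condition, and it is the one used
in the four-dimensional theorem of \cite{Gu}. Our proof depends on it. We do
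not establish the homological version of the Hofer--Zehnder conjecture for
degenerate maps, nor any version in dimension six or higher; see Remark
\ref{rk:limits}.
\end{Remark}

Let us describe the method. Suppose that $\varphi$ has finitely many periodic
points, all fixed, and that its Floer differential is non-zero. Smith theory
then forces the lowest energy occurring in the differential of $\varphi^k$ to
tend to infinity along suitable $k$; see \cite{CGG22a,Sh22}. In the semisimple
case this contradicts an upper bound on the boundary depth. In general no such
bound exists. We use the growth differently: it turns every identity that holds
up to chain homotopy into a congruence of very high order.

We apply this twice. First, we write the generator corresponding to a point
that looks like a local maximum as the pair-of-pants product of a large
\emph{positive} and a large \emph{negative} iterate of the same point. It
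follows that local maxima and minima do not take part in the differential.
Next, consider an iterate for which all rotation numbers are close to integers.
In dimension four, the first step makes a certain index inequality an equality,
and this makes a determinant of the equivariant pair-of-pants product highly
divisible. The divisibility passes to nearby iterates, where the indices rule
it out.

The equivariant product is due to Seidel \cite{Se} and to Shelukhin and Zhao
\cite{ShZh}. Comparing its divisibility with Conley--Zehnder indices is the
idea behind \cite{BSWX,CGG22b,Sh20}, where it is applied to the point class; we
apply it to the image of the differential. Zero-energy products of positive
iterates were used in \cite{CGG20}. The comparison of two close iterates by
continuation maps, with an action shift that is small relative to the relevant
action gaps, comes from \cite{Gu}.

\subsection{Organization of the paper}
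Section \ref{sec:conventions} fixes the notation. Section \ref{sec:Floer}
states the results from Floer theory that we need and derives two lemmas from
them. The main results are proved in Section \ref{sec:proofs}.

\section{Conventions and notation}
\label{sec:conventions}
From now on $(M,\omega)$ is a closed connected symplectic four-manifold.
Hamiltonians $H\colon S^1\times M\to\R$ are one-periodic in time, $X_H$ is
defined by $i_{X_H}\omega=-dH$, and $\varphi_H^t$ is its flow. After a time
reparametrization, $H_t=0$ for $t$ near $0$. For $k\in\Z$, define $H^{\nat k}$
by
$$
H^{\nat 0}=0,\qquad
H^{\nat(k+1)}_t=H^{\nat k}_t+H_t\circ(\varphi_H^t)^{-k}.
$$
This Hamiltonian is one-periodic, its flow is $(\varphi_H^t)^k$, and
\begin{equation}
\label{eq:close}
|H^{\nat k}-H^{\nat l}|\leq C_H|k-l|,\quad\text{where } C_H=\max|H|.
\end{equation}
We also set $H^{(k)}_t=kH_{kt}$. The flows of $H^{(k)}$ and $H^{\nat k}$ over
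$[0,1]$ are homotopic with fixed end-points. Negative $k$ are allowed
throughout.

The Conley--Zehnder index $\mu$ of a capped orbit is normalized so that a
non-degenerate maximum of a $C^2$-small function has index $2$. Let $x$ be a
contractible one-periodic orbit of $H$ all of whose iterates are
non-degenerate. Fix a capping of $x$ and give each iterate $x^k$ the induced
capping. Then
\begin{equation}
\label{eq:index}
\mu(x^k)=ka+\sum_{j=1}^{e}\big(2\lfloor k\alpha_j\rfloor+1\big)
\quad\text{for all } k\neq0;
\end{equation}
see \cite{Lo,SZ}. Here $a$ is an integer, $e=e(x)\in\{0,1,2\}$ is half the
number of eigenvalues of $x$ on the unit circle, and the $\alpha_j$ are
irrational. We call them the \emph{rotation numbers} of $x$. We write
$\{\alpha\}$ for the fractional part of $\alpha$.

Let $p$ be an odd prime and put $\rho=(p-1)/2$. For a ring $A$, denote by
$\Lambda_0(A)$ the ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in A$ and
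$0\leq\lambda_i\nearrow\infty$. We use three such rings:
$$
\Lambda_0=\Lambda_0(\F_p)\ \subset\
R=\Lambda_0\big(\F_p[[u]]\big)\ \subset\
L=\Lambda_0\big(\F_p((u))\big).
$$
The valuation $v$ of a series is its lowest exponent of $T$, and the
\emph{leading coefficient} is the coefficient of that power. For a vector or a
matrix, $v$ is the minimum over the entries. The \emph{constant term} is the
coefficient of $T^0$. We write $a\approx b$ when $a$ and $b$ have the same
constant term.

The rings $\Lambda_0$ and $L$ are valuation rings. In all three rings, an
element is invertible exactly when its constant term is.

\section{Floer complexes and power operations}
\label{sec:Floer}

\subsection{The Floer complex}
Four-manifolds are weakly monotone, so Floer theory with coefficients in $\F_p$
is available; see \cite{HS}. Let $K$ be a Hamiltonian whose contractible
one-periodic orbits are non-degenerate. Denote by $\CF(K)$ the free
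$\Lambda_0$-module generated by these orbits, graded by $\mu$ modulo $2$. The
differential $\p$ counts a Floer trajectory of energy $E$ with weight $T^E$.
Thus
$$
b(K):=v(\p)\in(0,\infty].
$$
In other words, $b(K)$ is the length of the shortest bar in the barcode of $K$.
The following properties are standard.
\begin{itemize}
\item[(F1)] Over the fraction field of $\Lambda_0$, the homology of $\CF(K)$
has dimension $\dim H_*(M;\F_p)$.
\item[(F2)] The complex depends only on the homotopy class of the flow with
fixed end-points, up to isomorphisms whose constant terms send each generator
to plus or minus the corresponding generator. In the same sense, the inverse
flow gives the dual complex.
\item[(F3)] If $|K-K'|\leq C$, then monotone homotopies from $K+C$ to $K'$ and
from $K'+C$ to $K$ induce even $\Lambda_0$-linear chain maps
$c\colon\CF(K)\to\CF(K')$ and $c'\colon\CF(K')\to\CF(K)$. The composition $c'c$
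is homotopic over $\Lambda_0$ to $T^{2C}$.
\end{itemize}
Since $\p$ is divisible by $T^{b(K)}$, property (F3) gives
\begin{equation}
\label{eq:cc}
c'c\equiv T^{2C}\mod T^{b(K)}.
\end{equation}

By the Smith normal form over $\Lambda_0$ (cf.\ \cite{UZ}), the module $\CF(K)$
has a homogeneous basis consisting of elements $\xi_1,\ldots,\xi_r$,
$\eta_1,\ldots,\eta_r$ and $\zeta_j$ such that
$$
\p\xi_i=T^{\beta_i}\eta_i,\qquad \p\eta_i=\p\zeta_j=0.
$$
We call it a \emph{normal basis}. Note that $b(K)=\min\beta_i$.

\subsection{Products of positive and negative iterates}
In the next lemma, $k_1$ and $k_2$ may have opposite signs.

\begin{Lemma}
\label{lemma:product}
Let $k_1$, $k_2$ and $l=k_1+k_2$ be non-zero integers such that the
contractible orbits of the corresponding three iterates of $H$ are
non-degenerate. Let $x$ be a contractible one-periodic orbit of $H$ with
\begin{equation}
\label{eq:additive}
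\mu(x^{k_1})+\mu(x^{k_2})-2=\mu(x^l).
\end{equation}
Then there is a chain $z\in\CF(H^{\nat l})$ with $z\approx x^l$ and
$$
v(\p z)\geq\min\big\{b(H^{\nat k_1}),\,b(H^{\nat k_2})\big\}.
$$
\end{Lemma}

\begin{proof}
We adapt the treatment of zero-energy curves in \cite{CGG20,Se}. By (F2), we
may work with the Hamiltonians $H^{(k)}$. Let $\Sigma$ be a pair of pants with
cylindrical ends. Since $l=k_1+k_2$, there is a smooth map
$\tau\colon\Sigma\to S^1$ equal to $k_1t$ and $k_2t$ on the two incoming ends
and to $lt$ on the outgoing end. Consider maps $w\colon\Sigma\to M$ satisfying
$$
\big(dw-X_{H_\tau}\otimes d\tau\big)^{0,1}=0.
$$
The Hamiltonian connection $H_\tau\,d\tau$ is flat, because it is pulled back
from the circle. Hence the energy of a solution equals the sum of the incoming
actions minus the outgoing action. Counting solutions with weight $T^E$ defines
a $\Lambda_0$-linear chain map
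$$
\CF(H^{(k_1)})\otimes\CF(H^{(k_2)})\to\CF(H^{(l)}).
$$
Let $z$ be the image of $x^{k_1}\otimes x^{k_2}$. The bound on $v(\p z)$
follows from the Leibniz rule.

A solution of zero energy satisfies $dw=X_{H_\tau}\otimes d\tau$. Therefore the
only one with the given inputs is $w=x\circ\tau$. Its output is $x^l$, and its
Fredholm index is zero by \eqref{eq:additive}. The linearization at $w$ is an
equation of the same type for a flat linear symplectic connection on $w^*TM$.
An element of its kernel decays exponentially on the ends, so the energy
identity for the linear equation shows that it is parallel. Being parallel and
decaying, it vanishes. Thus $w$ is regular and $z\approx\pm x^l$. It remains to
adjust the sign of $z$.
\end{proof}

\subsection{The equivariant pair-of-pants product}
Call $K$ \emph{$p$-perfect} if the contractible one-periodic orbits of $K$ and
of $K^{(p)}$ are non-degenerate and $x\mapsto x^p$ is a bijection between them.
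For such an orbit $x$, define its \emph{exponent} $m(x)$ by
\begin{equation}
\label{eq:m}
2m(x)=2(p-1)+\mu(x^p)-p\,\mu(x).
\end{equation}
This integer is independent of the capping.

A generator $\sigma$ of $\Z/p$ acts on $\CF(K)^{\otimes p}$ by cyclic
permutation, with Koszul signs. The group cochain complex of this action is
$$
C\big(\Z/p;\CF(K)^{\otimes p}\big)
=\CF(K)^{\otimes p}\otimes_{\Lambda_0}(R\oplus R\theta),
$$
where $\theta$ is odd. Its differential is the sum, with the usual signs, of
$\p$ and the maps $a\mapsto\theta(\sigma-1)a$ and
$\theta a\mapsto u(1+\sigma+\dots+\sigma^{p-1})a$.

The following theorem collects the known facts that we need about
$\Z/p$-equivariant Floer theory. The theory is constructed in
\cite{Se,ShZh,Sh22}. It is extended to weakly monotone manifolds in
\cite{AL,Su}, and to all closed manifolds in the foundational work of Bai and
Xu summarized in \cite[Section 2]{BSWX}. The non-vanishing of $c_x$ in (E3) is
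the local computation of \cite{ShZh}.

\begin{Theorem}
\label{thm:package}
Let $K$ be $p$-perfect. The equivariant Floer complex of $K^{(p)}$ is a
$\Z/2$-graded complex $(\hCF(K),\hp)$, free over $R$ on the elements $x^p$ and
$\theta x^p$. It has the following properties, in which all maps and homotopies
are $R$-linear.
\begin{itemize}
\item[(E1)] Setting $u=\theta=0$ gives the complex $\CF(K^{(p)})$.
\item[(E2)] There is an odd map $\Theta$, anticommuting with $\hp$, such that
$\Theta^2$ is null-homotopic, $\Theta x^p\approx\theta x^p$ and
$\Theta(\theta x^p)\approx0$.
\item[(E3)] There is an even chain map
$\wp\colon C(\Z/p;\CF(K)^{\otimes p})\to\hCF(K)$. For orbits $x_1,\ldots,x_p$
that are not all equal, $\wp(x_1\otimes\dots\otimes x_p)\approx0$. For a single
orbit $x$,
$$
\wp(x^{\otimes p})\approx c_x\,u^{m(x)}x^p\quad\text{with }c_x\in\F_p^\times.
$$
\item[(E4)] Let $K'$ also be $p$-perfect and let $c$ be as in {\rm (F3)}. There
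is a chain map $\hat c\colon\hCF(K)\to\hCF(K')$ such that $\hat c\,\wp$ is
homotopic to $\wp\,c^{\otimes p}$ and $\hat c\,\Theta$ is homotopic to
$\Theta\,\hat c$.
\end{itemize}
\end{Theorem}

\begin{Remark}
The map $\Theta$ is the action of the generator of $H^1(B\Z/p;\F_p)$. Here is a
quick way to obtain its chain-level properties. The equivariant complex is a
Borel construction, so it can be formed with coefficients in the module
$\F_p[\epsilon]/(\epsilon^3)$, on which $\sigma$ acts as $1+\epsilon$. The
differential and the continuation map then take the form
$\hp+\epsilon\Theta+\epsilon^2\Theta_2$ and $\hat c+\epsilon\hat c_1+\cdots$.
Expanding the equations for a differential and a chain map in powers of
$\epsilon$ gives the identities and homotopies involving $\Theta$. The
zero-energy part of the twisted differential is
$x^p\mapsto\epsilon\theta x^p$, $\theta x^p\mapsto u\epsilon^{p-1}x^p$, which
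gives the constant term of $\Theta$.
\end{Remark}

For a homogeneous chain $a\in\CF(K)$, set $\St(a)=\wp(a^{\otimes p})$. By (E3),
if $a\approx\sum a_xx$ with $a_x\in\F_p$, then
\begin{equation}
\label{eq:St}
\St(a)\approx\sum a_x\,c_x\,u^{m(x)}x^p.
\end{equation}
The next lemma is essentially the computation of the equivariant barcode in
\cite{Sh22}, except that we keep track of the powers of $u$.

\begin{Lemma}
\label{lemma:Tate}
Let $K$ be $p$-perfect, and fix a normal basis of $\CF(K)$.
\begin{itemize}
\item[(i)] There are $X_i\in\hCF(K)\otimes_RL$ and $\gamma_i\in\F_p^\times$
such that
$$
X_i\approx\St(\xi_i),\qquad
\hp X_i=\gamma_i\,u^{-\rho}\,T^{p\beta_i}\St(\eta_i).
$$
The elements $X_i$, $\St(\eta_i)$, $\St(\zeta_j)$ and their images under
$\Theta$ form a basis over $L$.
\item[(ii)] We have $v(\hp)\geq p\,b(K)$ and $b(K^{(p)})\geq p\,b(K)$.
\item[(iii)] For cycles $a,a'$ of the same parity and $\lambda\in\Lambda_0$,
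$$
\St(\lambda a+a')\equiv\lambda^p\St(a)+\St(a')\mod T^{p\,b(K)}.
$$
\end{itemize}
\end{Lemma}

\begin{proof}
Let $V=\F_p\xi\oplus\F_p\eta$ with $\p\xi=\eta$. Grade $V$ by integers so that
$\xi$ has the parity of $\xi_i$ and $\deg\eta=\deg\xi-1$, and put $\deg u=-2$
and $\deg\theta=-1$. The complex $V^{\otimes p}$ is bounded and acyclic, so its
Tate complex, obtained from the group cochain complex by inverting $u$, is
acyclic too.

For $0<j<p$, the tensors with exactly $j$ factors $\eta$ span a free
$\F_p[\Z/p]$-module, whose Tate cohomology vanishes. We can therefore correct
$\xi^{\otimes p}$ successively by terms with $1,\ldots,p-1$ factors $\eta$, and
obtain a Tate chain whose differential is a multiple of $\eta^{\otimes p}$.
This multiple is non-zero. Otherwise the chain would be a cycle, and hence a
boundary, whereas $\xi^{\otimes p}$ is non-zero in the Tate cohomology of the
quotient $\F_p\xi^{\otimes p}$. For degree reasons, the multiple is
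$\gamma_iu^{-\rho}\eta^{\otimes p}$ with $\gamma_i\in\F_p^\times$.

Substitute $\xi_i$ for $\xi$ and $T^{\beta_i}\eta_i$ for $\eta$, and apply
$\wp$. The result is $X_i$. By \eqref{eq:St} and (E2), the constant terms of
the elements listed in (i) form a basis over $\F_p((u))$. This proves (i).

In this basis, all entries of $\hp$ are divisible by $T^{p\,b(K)}$. Together
with (E1), this gives (ii).

Finally, $(a+a')^{\otimes p}-a^{\otimes p}-a'^{\otimes p}$ is the image of a
cycle under $1+\sigma+\dots+\sigma^{p-1}$. Its product with $u$ is therefore a
boundary in the group cochain complex. Hence
$u\big(\St(a+a')-\St(a)-\St(a')\big)$ is in the image of $\hp$, and (iii)
follows from (ii).
\end{proof}

\section{Proofs}
\label{sec:proofs}

\subsection{The number of periodic points}
The counting statement in Theorem \ref{thm:main} holds under a weaker
hypothesis, which involves only contractible orbits.

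\begin{Theorem}
\label{thm:count}
Let $H$ be a Hamiltonian on a closed connected symplectic four-manifold $M$.
Assume that all its contractible orbits of integer period are non-degenerate
and that the set $\CX\subset M$ of their initial points is finite. Then
$|\CX|=\dim H_*(M;\Q)$.
\end{Theorem}

\begin{proof}
Replacing $H$ by a sufficiently divisible even iterate does not change $\CX$.
So we may assume that every point of $\CX$ lies on a contractible one-periodic
orbit and that the integer $a$ in \eqref{eq:index} is even for all of them.
Write
$$
\CF(k)=\CF(H^{\nat k}),\qquad \hCF(k)=\hCF(H^{\nat k}),\qquad
b(k)=b(H^{\nat k}).
$$
For every $k\neq0$, we identify the generators of $\CF(k)$ with the points of
$\CX$. A generator $x$ is odd if $e(x)=1$ and even otherwise. Each
$H^{\nat k}$ is $p$-perfect for every odd prime $p$.

Choose an odd prime $p$ so large that $\dim H_*(M;\F_p)=\dim H_*(M;\Q)$ and
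\begin{equation}
\label{eq:p}
1/p<\{\alpha\}<1-1/p
\end{equation}
for every rotation number $\alpha$ of every point of $\CX$. Put $N=|\CX|$. By
(F1), the differential of $\CF(k)$ has rank
$$
r=\big(N-\dim H_*(M;\Q)\big)/2
$$
for all $k\neq0$. We assume that $r>0$ and derive a contradiction.

\begin{Lemma}
\label{lemma:growth}
For every $D>0$, the minimum of $b(k)$ over all $k$ with
$\big||k|-p^j\big|\leq D$ tends to infinity as $j\to\infty$.
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{lemma:growth}]
By (F2) and Lemma \ref{lemma:Tate}(ii), we have
$b(\pm p^j)\geq p^jb(1)$. It suffices to show that $b(k')\geq b(k)-2C$, where
$C=C_H|k-k'|$. We may assume that $b(k)>2C$. By \eqref{eq:close} and
\eqref{eq:cc}, the continuation map $c\colon\CF(k)\to\CF(k')$ is then an
$N\times N$ matrix, invertible over the fraction field, and $T^{2C}c^{-1}$ has
entries in $\Lambda_0$. The differential of $\CF(k')$ is $c\,\p\,c^{-1}$, and
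the inequality follows.
\end{proof}

We now single out two classes of iterates. Let $\vec\alpha\in\R^d$ be the
vector of all rotation numbers of all points of $\CX$. Let $G$ be the closure
of the subgroup of $\R^d/\Z^d$ generated by $\vec\alpha$, and let
$\mathfrak g\subset\R^d$ be its Lie algebra. We say that an integer $l\neq0$ is
\begin{itemize}
\item \emph{recurrent} if $l\vec\alpha\equiv\vec\nu$ modulo $\Z^d$ for some
$\vec\nu\in\mathfrak g$ with all coordinates in $(-1/p,\,1/p)$;
\item \emph{interior} if $1/p<\{l\alpha\}<1-1/p$ for every coordinate $\alpha$
of $\vec\alpha$.
\end{itemize}
Both classes are invariant under $l\mapsto-l$. Each is defined by requiring
$l\vec\alpha$ to lie in a non-empty open subset of $G$; for the second class,
non-emptiness follows from \eqref{eq:p}. Translation by $\vec\alpha$ is minimal
on $G$, so the visits to any non-empty open set have bounded gaps. Hence there
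is $D>0$ such that every interval of length $D$ in $(0,\infty)$ contains both a
recurrent and an interior integer.

Denote by $m_l(x)$ the exponent of $x$ as an orbit of $H^{\nat l}$. From
\eqref{eq:index} and \eqref{eq:m},
$$
m_l(x)=\big(2-e(x)\big)\rho+\sum_{j=1}^{e(x)}\big\lfloor p\{l\alpha_j\}\big\rfloor .
$$
When $l$ is recurrent, each term of the sum is $0$ or $2\rho$. When $l$ is
interior, each term is less than $2\rho$. Therefore,
\begin{align}
m_l(x)&\in\{0,\,2\rho,\,4\rho\}
  &&\text{if $l$ is recurrent and $x$ is even,}\label{eq:even}\\
m_l(x)&\in\{\rho,\,3\rho\}
  &&\text{if $l$ is recurrent and $x$ is odd,}\label{eq:odd}\\
m_l(x)&<3\rho
  &&\text{if $l$ is interior and $x$ is odd.}\label{eq:interior}
\end{align}
Also, $m_{-l}(x)=4\rho-m_l(x)$. For recurrent $l$, the points with exponent $0$
and $4\rho$ play the roles of local maxima and local minima.

\begin{Lemma}
\label{lemma:max}
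Let $l$ be recurrent and $m_l(x)=0$. Then $x$ is the constant term of a cycle
in $\CF(l)$.
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{lemma:max}]
We have $e(x)=2$. Let $\alpha_1,\alpha_2$ be the rotation numbers of $x$. The
corresponding coordinates $\nu_1,\nu_2$ of $\vec\nu$ are positive, and
$\{l\alpha_i\}=\nu_i$.

The vector $\vec\nu/2$ lies in $\mathfrak g$ and hence defines a point of $G$.
So the integers $k$ with $0<\{k\alpha_i\}<\nu_i$ for $i=1,2$ have bounded gaps.
For any such $k$,
$$
\lfloor k\alpha_i\rfloor+\lfloor(l-k)\alpha_i\rfloor=\lfloor l\alpha_i\rfloor,
\qquad i=1,2.
$$
By \eqref{eq:index}, condition \eqref{eq:additive} then holds with $k_1=k$ and
$k_2=l-k$.

Fix a normal basis of $\CF(l)$. Keeping $l$ fixed, choose $k$ as above within a
bounded distance of $p^j$, with $j$ large. By Lemma \ref{lemma:growth}, we can
arrange that $b(k)$ and $b(l-k)$ both exceed every $\beta_i$. Lemma
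\ref{lemma:product} gives a chain $z\approx x$ with $v(\p z)>\max\beta_i$. The
coefficient of each $\xi_i$ in $z$ must then have positive valuation. Deleting
these terms produces a cycle with the same constant term.
\end{proof}

The next lemma is where the dimension matters. We prove it after finishing the
proof of the theorem. Exterior powers below are those of free $R$-modules,
without regard to the grading.

\begin{Lemma}[Divisibility]
\label{lemma:div}
Let $l$ be recurrent. Fix a normal basis of $\CF(l)$, and let
$\eta_1,\ldots,\eta_s$ be the odd elements among the $\eta_i$. Then there exist
$\Omega\in\bigwedge^s\hCF(l)$ and $f\in R$, with
$f\approx\gamma u^{3\rho s}$ for some $\gamma\in\F_p^\times$, such that
$$
\Theta\St(\eta_1)\wedge\dots\wedge\Theta\St(\eta_s)\equiv f\,\Omega
\mod T^{p\,b(l)}.
$$
\end{Lemma}

Put $C=C_HD$. Choose a recurrent integer $l$ and an interior integer $l'$ in
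$[p^j,\,p^j+D]$. By Lemma \ref{lemma:growth}, we can take $j$ so large that
\begin{equation}
\label{eq:W}
W:=p\min\{b(l),\,b(l')\}>2pCN.
\end{equation}
Since $r>0$, the differential is non-zero on the even part of either $\CF(l)$
or its dual $\CF(-l)$. Replacing $(l,l')$ by $(-l,-l')$ if necessary, we may
assume that $s>0$ in Lemma \ref{lemma:div}.

Let $c\colon\CF(l)\to\CF(l')$ be the continuation map from (F3). By
\eqref{eq:cc} and \eqref{eq:W}, we have $v(ca)\leq v(a)+2C$ for every chain
$a$. Consider the chains in $\CF(l')$ that lie in the span of
$c\eta_1,\ldots,c\eta_s$ over the fraction field. They form a direct summand of
rank $s$; let $\eta'_1,\ldots,\eta'_s$ be a basis. The $\eta'_i$ are odd cycles
with linearly independent constant terms. Write
$$
c\eta_i=\sum_{h=1}^s g_{ih}\eta'_h.
$$
Every elementary divisor of the matrix $g$ has valuation at most $2C$, and so
\begin{equation}
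\label{eq:detg}
p\,v(\det g)\leq 2pCs<W.
\end{equation}

By Lemma \ref{lemma:Tate}(ii), the differentials of $\hCF(l)$ and $\hCF(l')$
vanish modulo $T^W$. Homotopic maps between these complexes are thus congruent
modulo $T^W$. Using (E4) and Lemma \ref{lemma:Tate}(iii), we obtain
$$
\hat c\,\Theta\St(\eta_i)\equiv\Theta\St(c\eta_i)
\equiv\sum_{h=1}^s g_{ih}^{\,p}\,\Theta\St(\eta'_h)\mod T^W.
$$
Applying $\bigwedge^s\hat c$ to the congruence of Lemma \ref{lemma:div} gives
\begin{equation}
\label{eq:final}
(\det g)^p\;\Theta\St(\eta'_1)\wedge\dots\wedge\Theta\St(\eta'_s)
\equiv f\,\Omega'\mod T^W
\end{equation}
for some $\Omega'\in\bigwedge^s\hCF(l')$.

Choose a set $P'$ of $s$ odd points on which the constant terms of the
$\eta'_i$ have a non-zero minor. Look at the coordinate of \eqref{eq:final}
along $\bigwedge_{x\in P'}\theta x^p$. On the left, by \eqref{eq:St} and (E2),
this coordinate has valuation $p\,v(\det g)$. Its leading coefficient is a
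non-zero constant times $u^{m'}$, where
$$
m'=\sum_{x\in P'}m_{l'}(x)<3\rho s
$$
by \eqref{eq:interior}. By \eqref{eq:detg}, the coordinate on the right has the
same leading coefficient. But the leading coefficient of any non-zero multiple
of $f$ in $R$ is divisible by $u^{3\rho s}$. This contradiction proves the
theorem, given Lemma \ref{lemma:div}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:div}]
For $S\subset\CX$, write $m(S)=\sum_{x\in S}m_l(x)$. The proof has three steps.

\subsubsection*{Step 1: an upper bound}
Let $A$ be the invertible $N\times N$ matrix over $\F_p$ whose columns are the
constant terms of the normal basis. Let $A_\eta$ be the $N\times r$ block of
columns of $A$ corresponding to the $\eta_i$, and let $A^\xi$ be the
$r\times N$ block of rows of $A^{-1}$ corresponding to the $\xi_i$. Choose
$r$-element sets $P,Q\subset\CX$ such that the rows $P$ of $A_\eta$ and the
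columns $Q$ of $A^\xi$ give non-zero minors.

Since the basis is homogeneous, $P$ consists of $s$ odd and $r-s$ even points,
while $Q$ consists of $s$ even and $r-s$ odd points.

Suppose that $m_l(x)=0$. By Lemma \ref{lemma:max}, $x$ is the constant term of
a cycle. So the column $x$ of $A^\xi$ vanishes, and $x\notin Q$. Suppose next
that $m_l(x)=4\rho$. Then $m_{-l}(x)=0$. By Lemma \ref{lemma:max} and (F2), the
functional dual to $x$ is the constant term of a cocycle on $\CF(l)$. A cocycle
vanishes on every $\eta_i$. So the row $x$ of $A_\eta$ vanishes, and
$x\notin P$.

Now \eqref{eq:even} and \eqref{eq:odd} give
\begin{equation}
\label{eq:upper}
m(P)\leq 3\rho s+2\rho(r-s),\qquad m(Q)\geq 2\rho s+\rho(r-s).
\end{equation}
In particular, $m(P)-m(Q)\leq\rho r$.

\subsubsection*{Step 2: the minors of $\hp$}
In the basis of Lemma \ref{lemma:Tate}(i), the differential $\hp$ sends $X_i$
and $\Theta X_i$ to $\pm\gamma_iu^{-\rho}T^{p\beta_i}$ times $\St(\eta_i)$ and
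$\Theta\St(\eta_i)$, respectively. It kills the other basis elements. Hence the
matrix of $\hp$ in the basis $\{x^p,\theta x^p\}$ factors over $L$ as
$$
\hp=U_1\,\Delta\,U_2.
$$
Here $U_1$ is the $2N\times2r$ matrix with columns $\St(\eta_i)$ and
$\Theta\St(\eta_i)$. The $2r\times2r$ matrix $\Delta$ is diagonal with entries
$\pm\gamma_iu^{-\rho}T^{p\beta_i}$. The rows of the $2r\times2N$ matrix $U_2$
are the elements of the dual basis corresponding to $X_i$ and $\Theta X_i$.

Thus $\hp$ has rank $2r$, and all its $2r\times2r$ minors have valuation at
least $\kappa=2p\sum\beta_i$. Let
$$
I=\{x^p,\theta x^p: x\in P\},\qquad J=\{x^p,\theta x^p: x\in Q\},
$$
and let $\hp_{IJ}$ be the submatrix with rows $I$ and columns $J$. By
\eqref{eq:St} and (E2), the minors of $U_1$ on $I$ and of $U_2$ on $J$ have
constant terms $u^{2m(P)}$ and $u^{-2m(Q)}$, up to factors in $\F_p^\times$.
Consequently,
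$$
T^{-\kappa}\det\hp_{IJ}\approx\gamma'\,u^{2(m(P)-m(Q)-\rho r)}
\quad\text{with }\gamma'\in\F_p^\times.
$$
The entries of $\hp$ lie in $R$, so no negative power of $u$ can occur. Hence
$m(P)-m(Q)\geq\rho r$, and both inequalities in \eqref{eq:upper} are
equalities. We conclude that
\begin{itemize}
\item[(a)] every odd point of $P$ has exponent $3\rho$;
\item[(b)] $T^{-\kappa}\det\hp_{IJ}$ is invertible in $R$.
\end{itemize}

\subsubsection*{Step 3: the image of $\hp$}
Let $B\subset\hCF(l)$ consist of the elements that lie in the image of $\hp$
over the fraction field of $L$. This is a graded $R$-submodule. It is invariant
under $\Theta$ and contains every $\St(\eta_i)$.

Let $\hp_J$ be the submatrix of $\hp$ formed by the columns $J$. By Cramer's
rule, every non-zero entry of $\hp_J\,\hp_{IJ}^{\,-1}$ is, up to sign, a
$2r\times2r$ minor of $\hp$ divided by $\det\hp_{IJ}$. By (b), these entries
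lie in $R$. The columns of this matrix span the image of $\hp$ over the
fraction field, and its rows $I$ form the identity matrix. Therefore the
coordinate projection $B\to R^I$ is an isomorphism.

For $x\in P$, let $y_x\in B$ be the element that projects to $x^p$. It has the
parity of $x$. By (E2), the projection of $\Theta y_x$ has constant term
$\theta x^p$. So the elements $y_x$ and $\Theta y_x$, for $x\in P$, form an
$R$-basis of $B$. For $i\leq s$ the element $\St(\eta_i)$ is odd, and thus
$$
\St(\eta_i)=\sum_{x\in P\text{ odd}}a_{ix}\,y_x
+\sum_{x\in P\text{ even}}a'_{ix}\,\Theta y_x
$$
with coefficients in $R$. Set $f=\det(a_{ix})$. The constant term of $a_{ix}$
is the constant term of the coordinate of $\St(\eta_i)$ along $x^p$. By
\eqref{eq:St}, (a) and the choice of $P$, we get $f\approx\gamma u^{3\rho s}$
with $\gamma\neq0$.

Finally, $\Theta^2$ is null-homotopic, so it vanishes modulo $T^{p\,b(l)}$ by
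Lemma \ref{lemma:Tate}(ii). Hence
$$
\Theta\St(\eta_i)\equiv\sum_{x\in P\text{ odd}}a_{ix}\,\Theta y_x
\mod T^{p\,b(l)}.
$$
The lemma follows, with $\Omega$ the wedge product of the $\Theta y_x$ over the
odd points $x\in P$.
\end{proof}

\begin{Remark}
\label{rk:limits}
Lemma \ref{lemma:max} uses the fact that a non-degenerate point which looks
like a maximum for some positive iterates also does so for some negative ones.
This fails for degenerate maxima. The dimension enters through \eqref{eq:even}
and \eqref{eq:odd}: once the extrema are removed, all even points have the same
exponent. In dimension six or higher, the analogue of \eqref{eq:upper} no
longer matches the lower bound from Step 2.
\end{Remark}

\subsection{Proof of Theorem \ref{thm:main} and the corollaries}
We use three further results.
\begin{itemize}
\item[(1)] Let $q$ be any prime. Suppose that $M$ carries a strongly
non-degenerate Hamiltonian diffeomorphism with finitely many periodic points,
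every iterate of which has exactly $\dim H_*(M;\F_q)$ contractible fixed
points. Then the $q$th quantum Steenrod power of the point class differs from
the classical one. Consequently, for every compatible almost complex structure,
a non-constant holomorphic sphere passes through every point of $M$. See
\cite[Theorem 1.2]{BSWX} and the discussion preceding it, and
\cite{CGG22b,Sh20} for earlier results with $q=2$.
\item[(2)] A closed connected symplectic four-manifold that contains, for a
generic compatible almost complex structure, a simple holomorphic sphere with
$c_1\geq2$ is a possibly trivial blow-up of $\CP^2$ or of an $S^2$-bundle over
a closed oriented surface. See \cite{Mc} and \cite[Chapter 7]{We}.
\item[(3)] On the monotone cubic surface, the quantum Steenrod square of the
point class equals the classical one \cite{SW}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
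Let $H$ generate $\varphi$. By Theorem \ref{thm:count}, the set $\CX$ has
$\dim H_*(M;\Q)$ elements. By Floer's inequality, every iterate of $\varphi$,
including $\varphi$ itself, has at least
$\dim H_*(M;\F_q)\geq\dim H_*(M;\Q)$ contractible fixed points. Hence every
point of $\CX$ is fixed, and the hypothesis of (1) holds for all primes $q$.

Take a generic compatible almost complex structure. It admits no simple spheres
with $c_1\leq0$ and at most countably many with $c_1=1$. By (1), holomorphic
spheres cover $M$, so some simple sphere has $c_1\geq2$. By (2), $M$ is either
a rational surface or a possibly trivial blow-up of an $S^2$-bundle over a
surface of genus $g\geq1$.

Suppose that the latter holds. Let $M'\to M$ be the double cover induced by a
connected double cover of the base. Then $b_1(M)=2g$ and $b_1(M')=4g-2$. The
contractible periodic orbits of the lifted Hamiltonian are exactly the lifts of
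those of $H$. Applying Theorem \ref{thm:count} to both manifolds, we get
$$
\dim H_*(M';\Q)=2\dim H_*(M;\Q).
$$
The sum of the Betti numbers of a closed oriented four-manifold is $\chi+4b_1$,
and $\chi(M')=2\chi(M)$. Thus $b_1(M')=2b_1(M)$, which is false.

Therefore $M$ is a rational surface. In particular it is simply connected, so
$\CX$ is the set of all periodic points of $\varphi$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:HZ} and \ref{cor:Conley}]
Only the statements about saddle-centers and the cubic surface remain to be
checked. Assume that $\varphi$ has finitely many periodic points. By Theorem
\ref{thm:main}, the map $\varphi^2$ has exactly $\chi(M)$ fixed points. By the
Lefschetz formula, each of them has fixed point index $+1$. A saddle-center
would have index $-1$ for $\varphi^2$, so there is none. Finally, the proof of
Theorem \ref{thm:main} shows that the hypothesis of (1) holds with $q=2$. On
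the monotone cubic surface this contradicts (3).
\end{proof}

\end{document}
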